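\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\gr}{\operatorname{graph}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}
\title[Exact Lagrangian surfaces]{Exact Lagrangian surfaces in cotangent bundles\\ and the prescribed phase equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Arnold's nearby Lagrangian conjecture asserts that a cotangent bundle contains only one closed exact Lagrangian submanifold, up to Hamiltonian isotopy. Floer theory gives a weaker kind of uniqueness. Seidel \cite{Se} showed that, under mild assumptions, such a submanifold of $T^*S^n$ is isomorphic to the zero-section in the Donaldson--Fukaya category, and he pointed out how far this is from an isotopy. The present paper closes the gap for surfaces.

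Let $\Sigma$ be a closed connected surface with $\chi(\Sigma)<0$, orientable or not, and let $X=T^*\Sigma$.

\begin{theorem}\label{main}
Every closed connected exact Lagrangian submanifold $L\subset X$ is Hamiltonian isotopic to the zero-section.
\end{theorem}

The four other closed surfaces have been treated before: $S^2$ and $\R P^2$ by Hind \cite{H1,H2}, the torus by Dimitroglou Rizell--Goodman--Ivrii \cite{DGI}, and the Klein bottle by Gao--Wu--Yuan \cite{GWY}. Hence the conjecture holds for every closed surface. Over a general base, work of Fukaya--Seidel--Smith \cite{FSS}, Nadler \cite{N}, Abouzaid \cite{A} and Kragh \cite{K} shows that the projection of $L$ is a homotopy equivalence, while a recent preprint \cite{O} gives a counterexample to the conjecture in high dimension. I know of no published case with $\chi(\Sigma)<0$. The earlier proofs for surfaces use holomorphic spheres in a rational compactification. No such compactification exists for orientable $\Sigma$ of genus at least two, because the zero-section then has positive self-intersection.

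Our approach is to regard $L$ as a special Lagrangian submanifold for a volume form which is not closed, and then to deform that form to the standard one. Solutions are pseudo-holomorphic curves, so they stay embedded, but there is no calibration to control their area. The proof has three parts.
\begin{itemize}
\item A bound on the lengths of the bars in the fibrewise barcodes of a solution implies a bound on its area (Section \ref{s:area}).
\item The bars can be bounded by barriers, which we call screens (Section \ref{s:eq}). Screens are easy to find in a large finite cover (Section \ref{s:proof}).
\item The conclusion descends along double covers, by a parity count of holomorphic cylinders (Section \ref{s:double}).
\end{itemize}

Dimension two is used in the area bound, and again in excluding singularities, so the argument says nothing about $T^*S^3$. Nor do we address the higher homotopy groups of the space of exact Lagrangians.

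\section{Phases and sheaves}

Fix a hyperbolic metric on $\Sigma$. Write $\pi:X\to\Sigma$ for the projection and $r=|p|$. Exact Lagrangians carry primitives, with signs such that the Hamiltonian $f\circ\pi$ takes the zero-section to $\gr(df)$ with primitive $f$. Hamiltonians are compactly supported unless an explicit formula says otherwise.

Let $J$ be a compatible almost complex structure. A Lagrangian plane transverse to the vertical plane $V$ is the graph of a symmetric map $V^\perp\to V$, with eigenvalues $\lambda_1,\lambda_2$. The function $\arctan\lambda_1+\arctan\lambda_2$ continues to a function $\theta$ on the fibrewise universal cover of the Lagrangian Grassmannian, whose points are the \emph{graded planes}. A graded plane transverse to $V$ has a \emph{degree} $d\in\Z$, independent of $J$, given by
\begin{equation}\label{deg}
\theta=\arctan\lambda_1+\arctan\lambda_2-\pi d.
\end{equation}
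Two transverse graded planes $\Lambda,A$ have an index $i=i(\Lambda,A)$. For the graphs of $du$ and $df$, in degree zero, this is the Morse index of $u-f$. In general,
\begin{equation}\label{index}
0<\theta(\Lambda)-\theta(A)+\pi i<2\pi .
\end{equation}
A \emph{phase function} is a function $\Theta=\theta-\vartheta$, for some $J$ and some $\vartheta:X\to\R$. Fibrewise linear symplectic maps preserve this class of functions. If $\Sigma$ is oriented, hyperk\"ahler rotation in each tangent space shows that the zeros of $\Theta$ are the complex lines of an almost complex structure $I$. If $\Sigma$ is not orientable, arguments involving $I$ are carried out in the orientation cover.

Let $\F=\Z/2$. By a \emph{sheaf} we mean an object of the bounded derived category of $\F$-sheaves on $\Sigma\times\R$ which vanishes for $t\ll0$, and whose microsupport consists of covectors $\zeta\,dq+\nu\,dt$ with $\nu\geq0$. A covector with $\nu>0$ \emph{lies over} the point $(q,-\zeta/\nu)\in X$. There are translations $T_c$ in the variable $t$, and natural maps $\tau_c:F\to T_cF$ for $c\geq0$. We write $\O_f$ for the constant sheaf on $\{t\geq f\}$.

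Stalks have restriction maps $F_{q,t}\to F_{q,t'}$ for $t'<t$. The \emph{generators} at $(q,t)$ are the cohomology of the homotopy fibre of this map, for $t'$ just below $t$. If there are finitely many generators over $q$, then $F|_{q\times\R}$ is a sum of \emph{bars} $\F_{[a,b)}[-j]$. Such a bar has degree $j$. Its lower end is a generator of degree $j$, and its upper end, if finite, is one of degree $j+1$. We use the following known facts.

\smallskip
(S1) A closed connected exact $L$ has a canonical grading and a unique sheaf $\E$ with microsupport its Legendrian lift, such that $\E=\F$ for $t\gg0$. Each sheet of the front contributes one generator, of degree \eqref{deg}. For $c\geq0$ one has $\operatorname{Hom}(\E,T_c\E)=\F$. The projection $L\to\Sigma$ is a homotopy equivalence. Reflecting $L$ by $p\mapsto-p$ turns a finite bar of degree $j$ into one of the same length and degree $-1-j$.

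(S2) A Hamiltonian isotopy induces an autoequivalence $\Phi$, which depends only on its homotopy class, commutes with $T_c$, and transports microsupports. If $H\geq0$, there is a natural continuation map $\kappa:F\to\Phi F$. It is compatible with concatenation and with homotopies through non-negative isotopies. More generally, $H\leq H'+c$ gives a map $\Phi\to T_c\Phi'$. If $H=c$ near the microsupport of $F$, then $\kappa=\tau_c$. The sheaf $\Cone(\kappa)$ is killed by $\tau_{2\max H}$, and its nonzero microsupport lies over the support of $H$.

(S3) Say that $F$ has \emph{slope} at most $N$ if $|\zeta|\leq N\nu$ on its microsupport. In flat coordinates this is a condition on each cohomology sheaf, and it passes to kernels and images. Over a convex ball of radius $\delta$ with centre $q$, the map $\tau_{2N\delta}$ factors through the constant family $T_{N\delta}F|_{q\times\R}$. The barcodes are $N$-Lipschitz in $q$.

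\smallskip
The same notions apply on coverings $\Sigma'\to\Sigma$. Consider sheaves which are either as in (S1) or Hamiltonian images of $\O_0$. Call two of them \emph{$c$-close} if there are maps $T_{-c}\A\to\A'\to T_c\A$ which are isomorphisms for $t\gg0$. Both composites are then $\tau_{2c}$, since the relevant morphism spaces are one-dimensional.

Pull $\E$ back to $\Sigma'$, and put
\[
M^j(\A)=H_c^{j-2}(\Sigma'\times\R;\,\E\otimes D\A),
\]
where $D$ is Verdier duality. This is contravariant in $\A$. Writing $Z(f)=\{t\leq f\}$, we have $M^j(\O_f)=H^j_c(Z(f);\E)$.

\begin{lemma}\label{morse}
Let $A_s$ be a non-negative Hamiltonian isotopy of Lagrangians in $T^*\Sigma'$, with sheaves $\A_s$, which as a family is transverse to $L$. Suppose that $i(TL,TA_s)>j$ at every transverse intersection where the Hamiltonian is positive. Then $M^j(T_a\A_1)\to M^j(T_a\A_0)$ is injective for almost every $a$. The same holds for the graphs of a non-decreasing family of functions which tend to $-\infty$ at infinity.
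\end{lemma}

\begin{proof}
The intersection points form a one-manifold, on which the difference of the primitives has differential $H\,ds$. For a regular value $a$, the Legendrian lifts therefore meet finitely often, and only at transverse intersections with $H>0$. By the microlocal Morse lemma, $M^*$ changes only at those times, and each crossing contributes $\F[-i]$ to the homotopy fibre of the restriction map. In the last assertion only a compact part of the graphs matters, because $\E=0$ for $t\ll0$.
\end{proof}

{\em References.} The framework is due to Kashiwara--Schapira \cite{KS} and Tamarkin \cite{T}. For (S1) see \cite{G}, and for the comparison of indices see the appendix of \cite{I}. For (S2) see \cite{GKS,Ku,KSZ}, and for (S3) see \cite[\S3.5, \S5.2]{KS} and \cite{AI}.

\section{An area bound}\label{s:area}

\begin{theorem}\label{area}
Let $\Theta_n\to\Theta$ be a convergent sequence of phase functions. Let $L_n$ be closed connected exact Lagrangians in a fixed compact subset of $X$, with $\Theta_n(TL_n)=0$. Suppose that the finite bars of their sheaves $\E_n$, over generic points of $\Sigma$, have uniformly bounded length. Then the areas of the $L_n$ are bounded.
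\end{theorem}

We may assume that $\Sigma$ is oriented, and we may discard finitely many $n$. In this section we work with sequences of sheaves and morphisms, and usually omit the index.

Call a sheaf \emph{elementary} if it is a Hamiltonian image of the constant sheaf on $\sigma\times[0,\infty)$, for a closed smooth simplex $\sigma\subset\Sigma$. A sequence is \emph{bounded} if its terms are iterated extensions of a bounded number of shifts and translates of elementary sheaves, taken from a fixed finite list. The number of generators of such a sequence over $q$ has bounded integral over $\Sigma$.

Bounded sequences form a triangulated subcategory, which is preserved by Hamiltonian isotopies. A morphism is \emph{small} if it factors through a bounded sequence, or equivalently, if it vanishes in the Verdier quotient. If $\tau_a$ and $\tau_b$ are small on two terms of an exact triangle, then $\tau_{a+b}$ is small on the third.

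\begin{lemma}\label{approx}
Let $F$ have uniformly bounded slope, and let $\delta>0$. Suppose that every nonempty open set contains points $q_n$ over which $F_n$ has finitely many generators, and a bounded number of bars longer than $\delta$. Then $\tau_{9\delta}$ is small on $F$.
\end{lemma}

\begin{proof}
Take a fine triangulation, and consider the restriction of $F$ to an open simplex, extended by zero. By (S3), its map $\tau_{3\delta}$ factors through the constant family formed by the long bars at a nearby point. That family is a bounded sequence. Now filter by the three skeleta.
\end{proof}

Thus $\tau_c$ is small on $\E$ for some $c$. The next lemma lets us decrease $c$.

\begin{lemma}\label{local}
Every point of $X$ has a neighbourhood $U$ with the following property. Let $\Phi$ and $\Phi'$ come from sufficiently $C^2$-small Hamiltonians, the first being non-negative and supported in $U$. Let $\E'=T_a\Phi'\E$, with continuation map $\kappa:\E'\to\Phi\E'$. If $v:\E\to\E'$ is such that $\kappa v$ is small, then $\tau_\delta v$ is small for every $\delta>0$.
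\end{lemma}

\begin{proof}
Choose coordinates $(q_1,q_2)$ on $\Sigma$. After a Hamiltonian diffeomorphism, we may assume that the zeros of $\Theta$ at the given point have Euclidean phase $-\pi/2$. There is then a neighbourhood $U'$ in which the $L_n$, and their images under all $C^1$-small Hamiltonian diffeomorphisms, have Euclidean phase in $(-\pi,0)$. By \eqref{deg}, each of their sheets $t=f(q)$ in $U'$ satisfies
\begin{equation}\label{signs}
d=0\text{ and }\Delta f<0,\qquad\text{or}\qquad d=1\text{ and }\Delta f>0.
\end{equation}
Take $U$ relatively compact in $U'$.

\emph{Step 1: localization.} Factor $\kappa v$ through a bounded sequence $B$, and put $K=\Cone(\Phi^{-1}B\to\E')$. By naturality, the composite $\E\to\E'\to K\to\Phi K$ vanishes. So $\E\to K$ factors through
\[
Y=\Cone(K\to\Phi K)[-1].
\]
Let $\Psi$ come from a $C^2$-small non-negative Hamiltonian supported in $U'$, equal near $\overline U$ to a constant $\epsilon$. If the Hamiltonian of $\Phi$ is at most $\epsilon/2$, the map $\Psi^{-1}Y\to Y$ is $\tau_\epsilon=0$. Hence $\E\to Y$ factors through a map
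\[
u:G\longrightarrow Y,\qquad G=\Cone(\Psi^{-1}\E\to\E).
\]
Since $\E'\to K$ is invertible in the quotient, it suffices to show that $\tau_\delta u$ is small.

The sheaves $G$ and $Y$ have compact support, microsupport over $U'$, and bars of uniformly bounded length. Call the sheets coming from $B$ and $\Phi^{-1}B$ \emph{extra}. By \eqref{signs}, the generators of $G$ have degree at most $1$, and those of degree $1$ lie on sheets with $\Delta f>0$. Apart from those on extra sheets, the generators of $Y$ have degree at least $0$, and those of degree $0$ lie on sheets with $\Delta f<0$.

In particular $H^jG=0$ for $j>0$; this holds over generic points, hence everywhere by (S3). Let $\I$ be the image of $H^0G\to H^0Y$. Then $u$ factors through the homotopy fibre $Y'$ of the map from the truncation $Y^{\leq0}$ to $H^0Y/\I$. Its cohomology sheaves are $\I$ and the $H^jY$ with $j<0$, so it has bounded slope. By Lemma \ref{approx} and Chebyshev's inequality, it suffices to bound the integral over $q$ of the total length of its bars.

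The bars of negative degree begin on extra sheets, so their contribution is bounded. It remains to bound $\int P\,dq$ from above, where
\[
P(q)=\int_\R\chi(Y'_{q,t})\,dt .
\]

\emph{Step 2: a differential inequality.} For almost every $q$, sheets which have the same height over $q$ have the same $2$-jet there. Choose one sheet $f_i$ at each height, and let $m_i$ be the drop in $\chi(Y')$ across it, so that $P=\sum m_if_i$. We claim that, as distributions,
\begin{equation}\label{convex}
\partial_k^2P\ \geq\ \sum m_i\,\partial_k^2f_i\qquad(k=1,2).
\end{equation}
Granting this, consider the contributions to $\sum m_i\Delta f_i$.
\begin{itemize}
\item An upper end of a bar of $\I$ lies at a generator of $G$ of degree $1$, because $\I$ is a quotient of $H^0G$. It contributes $\Delta f>0$.
\item Lower ends of bars of $\I\subset H^0Y$, and upper ends of bars of $H^{-1}Y$, account for distinct generators of $Y$ of degree $0$. Each contributes $-\Delta f$. This is positive unless all the degree $0$ generators at that height come from extra sheets.
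\item All other ends are generators of $Y$ of negative degree, and come from extra sheets.
\end{itemize}
Hence $\Delta P\geq-C\sum_{\mathrm{extra}}|\Delta f|$. The form $\Delta f\,dq_1\wedge dq_2$ is the restriction of $dp_1\wedge dq_2+dq_1\wedge dp_2$, so the right side has bounded integral. Test against a function $\text{const}-|q|^2$ which is positive on $\pi(U')$. This gives $\int P\,dq\leq C$, as required.

\emph{Step 3: proof of \eqref{convex}.} Before forming $Y'$, make a further small generic linear symplectic change of coordinates, which preserves \eqref{signs}. The non-graphical loci of our countably many Legendrian surfaces then consist of curves and isolated points. So over almost every line parallel to an axis, the fronts consist of finitely many graphs over closed intervals. These are $C^1$, smooth in the interior, and have integrable second derivatives. All our sheaves are locally constant off these graphs, so $P$ is continuous on the line. We show that at each of its points,
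\begin{equation}\label{kink}
\liminf_{h\downarrow0}\frac{P(s+h)+P(s-h)-2P(s)}{h}\geq0 .
\end{equation}

Put a point of the front at the origin, and let $\sigma$ differ from the slopes of all graphs through it. For $F=G$ or $Y$, let $F_+,F_-$ be the stalks just above and below the origin. Let $F_l,F_r$ be the stalks at $\mp(h,\sigma h)$, for small $h$. There is a natural exact triangle
\[
F_+\longrightarrow F_l\oplus F_r\longrightarrow F_- .
\]
Indeed, the cohomology of the segment joining $\mp(h,\sigma h)$ is $F_+$. Pushing its midpoint down slightly is a non-characteristic deformation. The two halves of the bent segment have cohomology $F_l$ and $F_r$, and Mayer--Vietoris gives the triangle.

Let $e$ be the dimension of the kernel of $H^0Y_+\to H^0Y_l\oplus H^0Y_r$, and consider
\[
\chi(Y'_l)+\chi(Y'_r)-\chi(Y'_+)-\chi(Y'_-).
\]
By the long exact sequence for $Y$, the negative degrees contribute exactly $e$. In the complex $\I_+\to\I_l\oplus\I_r\to\I_-$, the first map has kernel of dimension at most $e$, and the second is onto because $H^1G=0$. So degree zero contributes at least $-e$, and the total is non-negative. Integrating over $\sigma$, and summing over the points of the front above $s$, gives \eqref{kink}.

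Away from the ends of the intervals, $P$ agrees at each point with one of finitely many smooth functions. Suppose a parabola touches $P$ from above. By \eqref{kink}, one of those functions is tangent to it, and lies below it along a sequence converging to the point of contact. This bounds the second derivative of the parabola from below, so $P$ is locally semiconvex. Hence $P''$ is at least its absolutely continuous part $\sum m_if_i''$. At the finitely many ends, \eqref{kink} says that $P'$ can only jump upwards. Fubini's theorem now gives \eqref{convex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{area}]
Choose functions $\rho_1,\dots,\rho_m\geq0$, supported in neighbourhoods as in Lemma \ref{local}, whose sum is $1$ near the given compact set. Let $\Phi_i$ come from $\epsilon(\rho_1+\dots+\rho_i)$. For small $\epsilon$, the map $\tau_\epsilon$ is the composite
\[
\E\to\Phi_1\E\to\dots\to\Phi_m\E=T_\epsilon\E,
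\]
and Lemma \ref{local} applies to each arrow. So if $\tau_{a+\epsilon}$ is small on $\E$, then so is $\tau_{a+\delta}$ for every $\delta>0$. Since $\epsilon$ does not depend on $a\geq0$, it follows that $\tau_\delta$ is small on $\E$ for every $\delta>0$.

Suppose that the areas $N_n$ tend to infinity along a subsequence. We may assume that the currents $L_n/N_n$ converge to a current $T$. It is nonzero, because it is positive on the K\"ahler form of the limiting almost complex structure.

Let $\alpha$ be the pullback of the area form of $\Sigma$. Take $H\geq0$, with flow $\phi_s$, and let $G$ be the cone of the continuation map of $\E$ for time $\epsilon$. Summing the heights of the sheets with signs gives
\[
\Big|\int_\Sigma\int_\R\chi(G_{q,t})\,dt\,\alpha\Big|
=\Big|\int_0^\epsilon\!\int_{\phi_s(L_n)}H\alpha\,ds\Big| .
\]
As $\tau_\delta$ is small on $G$, the bars longer than $\delta$ contribute at most a constant $C_\delta$ to the left side. The others contribute at most $C\delta N_n$. Divide by $N_n$, let $n\to\infty$ and then $\delta\to0$, and differentiate at $\epsilon=0$. The result is $T(H\alpha)=0$.

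This argument used only smallness, so it also gives $T(H\phi^*\alpha)=0$ for every Hamiltonian diffeomorphism $\phi$. At each point the forms $\phi^*\alpha$ span the primitive two-forms. Moreover $T(H\omega)=0$, since the $L_n$ are Lagrangian. Hence $T=0$, which is a contradiction.
\end{proof}

{\em References.} Approximations like Lemma \ref{approx} appear in \cite{GV,ABC}. The triangle in Step 3 is a form of the crossing condition in \cite{STZ}. That volume controls the number of long bars is the basis of \cite{CGG}; Theorem \ref{area} goes in the other direction.

\section{The prescribed phase equation}\label{s:eq}

Let $L$ be as in Theorem \ref{main}. By (S1) it has a Weinstein neighbourhood given by an embedding $j$, defined near the zero-section of $X$, with $\pi j$ homotopic to $\pi$. Fix $R_0$ with $L\subset\{r<R_0\}$. Choose $J$ to be the Sasaki structure for $r\geq R_0$, and such that $L$ is orthogonal to the $j$-images of the fibres.

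Let $Q\geq0$ be a symmetric form on a tangent space, which is either zero or has Lagrangian kernel. Write $e^{-Q}$ for the symplectic shear that subtracts $Q$ from the Hessians of planes transverse to the kernel. The shears $e^{-\mu Q}$, $\mu\in\R$, change $\theta$ by at most $2\pi$. Let $Q_0$ be the pullback of the metric by $\pi$.

A \emph{background} is a pair $(\vartheta,Q)$, where $\vartheta$ is a compactly supported function, and $Q$ is a smooth field of such forms, equal to $Q_0$ for $r\geq R_0$. Given a large $R$, take a cutoff $\beta(r)\geq0$, equal to $1$ for $r\leq R$ and to $0$ for $r\geq R+\frac12$. Put
\[
Q_\mu=\big(\mu\beta+r(1-\beta)\big)Q,\qquad
\Theta_\mu(A)=\theta(e^{-Q_\mu}A)-\vartheta .
\]
A \emph{solution} consists of a number $\mu$ and a closed connected exact Lagrangian $L'\subset\{r\leq R+1\}$, with its canonical grading, such that $\Theta_\mu(TL')=0$.

An \emph{upper screen} consists of the following data:
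\begin{itemize}
\item a covering $\Sigma'\to\Sigma$, and an embedded closed ball $B\subset\Sigma'$ with centre $q$ and radius $2\rho_0$;
\item a constant $c\geq0$, and a function $f\geq0$ supported within distance $\rho_0$ of $q$, with
\begin{equation}\label{tall}
f(q)\geq4c+2R_0\rho_0+2;
\end{equation}
\item a non-negative Hamiltonian isotopy $A_s\subset T^*\Sigma'$, $s\in[0,1]$, with sheaves $\A_s$, such that $\A_0$ and $\A_1$ are $c$-close to $\O_0$ and $\O_f$ respectively.
\end{itemize}
Its \emph{moving part} is the closure of the set of points of the $A_s$ where the Hamiltonian is positive. Its \emph{outer part} is $\pi^{-1}(B)\cap\{r\geq R_0\}$. Its \emph{zone} is the image in $X$ of the union of these two sets.

A background is \emph{adapted} to the screen if $\vartheta\leq0$ on the outer part, and if each tangent plane $A$ along the moving part satisfies one of two conditions:
\begin{itemize}
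\item[(a)] $\theta(A)>\vartheta+2\pi$;
\item[(b)] $Q\neq0$, the plane $A$ is transverse to $\ker Q$, and $\vartheta\leq\theta((\ker Q)^\perp)$. Here $(\ker Q)^\perp$ is graded by joining it to $A$ through planes transverse to $\ker Q$.
\end{itemize}
In case (b), $\theta(e^{-\mu Q}A)-\theta((\ker Q)^\perp)$ lies in $(-\pi,\pi)$, and tends to $\pi$ as $\mu\to-\infty$. So in both cases, for large $R$,
\begin{equation}\label{barrier}
\Theta_\mu(A)>-\pi\ \text{ for all }\mu,\qquad \Theta_\mu(A)>0\ \text{ for }\mu\ll0 .
\end{equation}
Lowering $\vartheta$ preserves adaptedness. \emph{Lower screens} are defined by reflection in $p\mapsto-p$. They use $-f$, non-positive isotopies, and the opposite inequalities for phases.

\begin{lemma}\label{screen}
Consider a compact family of backgrounds adapted to an upper screen, and let $R$ be large. Then for all solutions, $\mu$ is uniformly bounded below, and the bars of negative degree have uniformly bounded length.
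\end{lemma}

\begin{proof}
On the universal cover, let $\rho$ be the distance from a lift of $q$. For large $N$ put
\[
u_1=\tfrac12-\sqrt{N^2\rho^2+\tfrac14},\qquad\text{so that}\quad -N\rho\leq u_1\leq\tfrac12-N\rho .
\]
Choose a decreasing radial function $u_0$, with $u_0(0)=0$ and $|u_0'|\leq|u_1'|$, as follows. It equals $u_1$ until the slope reaches $\frac32R_0$, and has at least that slope afterwards. Its slope is at most $2R_0$ for $\rho\leq\rho_0$, and equals that of $u_1$ for $\rho\geq2\rho_0$. For large $N$ we have $f\geq f(q)-1+u_1$ everywhere, and $1+u_1\leq\min(u_0,-2R_0\rho_0)$ for $\rho\geq\rho_0$.

Consider the graphs of the linear interpolation between $u_1$ and $u_0$. Where they move, they have $r>R_0$, and they lie either over $B$ or in $\{r\geq N/2\}$. We take $N$ so large that $\vartheta=0$ on the latter set. Then (b) holds along them. We treat two cases.
\begin{itemize}
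\item $j<0$, $\mu$ is arbitrary, and $N>2(R+1)$.
\item $j=0$, $N\leq R$, and $\mu\ll0$. The graphs have bounded Hessians, so the second inequality in \eqref{barrier} holds uniformly along them.
\end{itemize}
In either case, \eqref{index} shows that a solution meets the moving parts of these graphs and of the screen only in index greater than $j$. The inequalities are strict, so we can perturb the solution to achieve transversality and apply Lemma \ref{morse}. Let $\E$ be its sheaf. All cohomology below has coefficients in $\E$.

\emph{Claim.} Let $a$ be generic. Let $m\in H^j(Z(g))$, where $g\geq a+1+u_0$ everywhere and $g\geq a+f$ for $\rho\leq\rho_0$. If $m$ vanishes on $Z(a+u_1)$, then it vanishes on $Z(a+1+u_1)$.

By Lemma \ref{morse}, $m$ vanishes on $Z(a+u_0)$, so it lifts to a class relative to that set. Put $a_0=a-2R_0\rho_0$. Restrict the relative class to $\{a_0<t\leq a_0+f\}$ over the ball $\{\rho\leq\rho_0\}$, and extend by zero over $\Sigma'$. This gives $z\in M^j(\O_{a_0+f})$ which vanishes in $M^j(\O_{a_0})$. Follow $z$ along
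\begin{multline*}
M^j(\O_{a_0+f})\to M^j(T_{a_0-c}\A_1)\to M^j(T_{a_0-c}\A_0)\\
\to M^j(\O_{a_0-2c})\to M^j(T_{a_0-3c}\A_0).
\end{multline*}
It dies at the fourth term, because the first three arrows compose to the restriction map. By Lemma \ref{morse} it therefore vanishes in $M^j(T_{a_0-3c}\A_1)$, and hence on $Z(a_0+f-4c)$. By \eqref{tall}, the set $Z(a+1+u_1)$ projects into this one. Its part with $t\leq a_0$ lies in $Z(a+u_0)$, and the rest lies over $\{\rho\leq\rho_0\}$. So the pullback of $z$ to it is the restriction of $m$. This proves the claim.

For $j=0$, let $m$ be the class which restricts to the nonzero section of $\E$ for $t\gg0$. It vanishes on $Z(a+u_1)$ for $a\ll0$. By induction it does so for arbitrarily large $a$, which is absurd. So there are no solutions with $\mu\ll0$.

For $j<0$, the slope of $\E$ is less than $N$, so $H^*(Z(b-N\rho))=H^*(\E_{q,b})$ for all $b$. Suppose there is a bar $[a',b')$ of degree $j$ over $q$. It defines a class $m$ on $Z(g)$, where $g=b-N\rho$ and $b$ is just below $b'$. Choose a generic $a\in(a'-1,a'-\frac12)$. If $b'-a'$ exceeds a fixed constant, then $g$ satisfies the hypotheses of the claim. But $m$ vanishes on $Z(a+u_1)$ and is nonzero at $(q,a+1)$, a contradiction. This bounds the bars over $q$, and (S3) bounds them elsewhere.
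\end{proof}

\begin{prop}\label{continuity}
Consider a path of backgrounds made up of finitely many segments, each adapted to some upper screen and some lower screen. Let $R$ be large. If the first background has a solution, then the last one has a solution which is Hamiltonian isotopic to it.
\end{prop}

\begin{proof}
By Lemma \ref{screen} and its reflection, $\mu$ and the lengths of all finite bars are bounded along the path. Consider the set of parameters admitting a solution in the given isotopy class. We show that it is open and closed.

First, no solution touches $\{r=R+1\}$. At a point of contact its tangent plane is not vertical, so the equation makes it locally the graph of $du$ with $\Delta u=2|\nabla u|$. At a maximum of $|\nabla u|$, Bochner's formula gives
\[
\tfrac12\Delta|\nabla u|^2=|\nabla^2u|^2-|\nabla u|^2\geq\tfrac12(\Delta u)^2-|\nabla u|^2>0,
\]
which is impossible.

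Exact deformations of a solution $L'$ are given by functions $h$ modulo constants. The linearized equation has the form $(h,\dot\mu)\mapsto \mathcal Ph-\dot\mu\,w$. Here $\mathcal P$ is a scalar second order elliptic operator without zeroth order term, and $w\geq0$ vanishes only where $\beta Q|_{TL'}=0$. If $w$ vanished identically, $L'$ would be a solution for every $\mu$, which we have excluded. So the maximum principle shows that the linearization is injective. It has index zero, and the implicit function theorem gives openness.

Now take solutions for a convergent sequence of parameters, with $\mu$ convergent. By Theorem \ref{area} they have bounded area. By Gromov compactness, which requires only that bound, a subsequence converges to a stable $I$-holomorphic map. Its arithmetic genus is that of $\Sigma$, and it has degree $\pm1$ over $\Sigma$. Components of smaller genus have degree zero. So there is one component of full genus, which is simple, and the others are null-homologous spheres. If some sphere were nonconstant, then a nonconstant one would meet the main component, contradicting positivity of intersections. So there are no spheres, and the adjunction formula shows that the limit is embedded. The convergence is therefore smooth, and the limit is a solution in the same isotopy class.
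\end{proof}

Call a screen \emph{graphical near $L$} if, near $L$, its moving part consists of $j$-images of graphs over $\Sigma$, with the grading that graphs inherit from $L$.

\begin{prop}\label{chain}
Suppose that there are upper and lower screens $S_i^\pm$, $0\leq i\leq m$, with zones $Z_i^\pm$, such that
\begin{enumerate}
\item $S_0^\pm$ are graphical near $L$;
\item $Z_i^+\cap Z_k^-=\emptyset$ whenever $|i-k|\leq1$;
\item $\pi(Z_m^+\cup Z_m^-)\neq\Sigma$.
\end{enumerate}
Then $L$ is Hamiltonian isotopic to the zero-section.
\end{prop}

\begin{proof}
Start with a background such that $Q=j_*Q_0$ and $\vartheta=\theta((\ker Q)^\perp)$ near $L$, with $\vartheta$ supported in $\{r<R_0\}$. Then $(L,0)$ is a solution, and (b) holds for $S_0^\pm$ on a neighbourhood of $L$. Lower $\vartheta$ near the rest of the moving part of $S_0^+$ until (a) holds, and raise it similarly for $S_0^-$. By (2), each change can be made away from $L$ and from the opposite zone. The resulting background is adapted to $S_0^\pm$, and $(L,0)$ is still a solution.

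In the same way, a background adapted to $S_i^\pm$ can be deformed, through such backgrounds, to one which is also adapted to $S_{i+1}^\pm$. Having reached $S_m^\pm$, use (3) to deform the background away from their zones, until it equals $(0,Q_0)$ over some disc. To change the kernel of $Q$, first scale $Q$ to zero.

Over that disc, the isotopies $\gr(\pm s\,df)$ are screens with $c=0$, and they satisfy (b). Using them, deform the background to $(0,Q_0)$ everywhere. By Proposition \ref{continuity}, $L$ is Hamiltonian isotopic to a solution $L'$ for this last background. The cotangent fibres are now $I$-holomorphic, and they have intersection number $\pm1$ with $L'$. So $L'$ meets each of them once, transversally, and is the graph of an exact one-form.
\end{proof}

{\em References.} The use of \eqref{index} as a maximum principle comes from Thomas--Yau \cite{TY}. Continuity methods in which a holomorphic volume form varies are discussed by Li \cite{L}, following ideas of Joyce. Controlling a Lagrangian by its barcode in one fibre is an idea of Biran--Cornea \cite{BC}.

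\section{Double covers}\label{s:double}

\begin{prop}\label{descent}
Let $\tilde\Sigma\to\Sigma$ be a connected double cover. If the preimage $\tilde L\subset\tilde X=T^*\tilde\Sigma$ is Hamiltonian isotopic to the zero-section, then so is $L$.
\end{prop}

The surface $\Sigma$ contains a one-holed torus. One of the curves of slopes $0,1,\infty$ in it lifts to $\tilde\Sigma$. So there is a two-sided simple closed geodesic $\gamma$ with two lifts $\gamma_1,\gamma_2$. Take Fermi coordinates $(x,y)$ with $\gamma=\{x=0\}$, and dual coordinates $(\xi,\eta)$. The symplectic cylinder $C_0=T^*\gamma=\{x=\xi=0\}$ consists of $\gamma$ and the cones over the two corresponding Reeb orbits $\gamma^\pm$.

\begin{lemma}\label{cylinder}
There are a properly embedded cylinder $C\subset X$, and a Hamiltonian diffeomorphism $\phi$ of $\tilde X$, such that $\phi$ equals the lift $\tilde\jmath$ of $j$ near the zero-section, and takes the preimage of $C_0$ to the preimage of $C$.
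\end{lemma}

\begin{proof}
Homotopic diffeomorphisms of a surface are isotopic, and Weinstein neighbourhoods are unique up to isotopy. So the hypothesis gives a Hamiltonian diffeomorphism $\phi_0$ equal to $\tilde\jmath$ near the zero-section.

Both ends of $X\setminus L$ are modelled on the symplectization of the unit cotangent bundle. Choose a generic compatible almost complex structure which is cylindrical at the ends. For each sign, consider the holomorphic cylinders with one positive and one negative end, both asymptotic to $\gamma^\pm$. Their lifts are exactly the analogous cylinders in $\tilde X\setminus\tilde L$ for the four orbits $\gamma_i^\pm$. All are simple and regular. They have index zero, as one sees by using $\phi_0$. The deck transformation acts on the set $\mathcal M$ of quadruples consisting of one cylinder for each of the four orbits.

Join the lifted almost complex structure, by a generic path fixed at the ends, to the image under $\phi_0$ of the translation-invariant one. The parametrized moduli space of quadruples is a one-manifold. It is compact. Indeed, no Reeb orbit is contractible in $\tilde X$, so a limit building is a chain of cylinders. Each free homotopy class contains just one closed geodesic, so the symplectization levels have zero energy and are trivial. For the same reason, there is exactly one quadruple at the translation-invariant end of the path.

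Straighten the ends of a quadruple, and close it up along $\tilde\jmath(\gamma_1\cup\gamma_2)$. Call the quadruple \emph{standard} if the result is the image of $T^*\gamma_1\cup T^*\gamma_2$ under a Hamiltonian diffeomorphism equal to $\tilde\jmath$ near the zero-section. This property is constant on components of the parametrized moduli space. The four orbits are simple and distinct, so by positivity of intersections a family containing one disjoint embedded quadruple consists entirely of such. Moreover, a compactly supported isotopy of symplectic submanifolds is induced by a Hamiltonian isotopy.

It follows that $\mathcal M$ contains an odd number of standard quadruples. The deck transformation permutes them, so it fixes one. That quadruple descends to the required cylinder.
\end{proof}

\begin{lemma}\label{map}
There is a smooth map $U:X\to X$, equal to the identity outside a compact set, with $U^{-1}(C_0)=C$, whose lift to $\tilde X$ agrees with $\phi^{-1}$ near $\tilde L\cup\phi(T^*\gamma_1)$.
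\end{lemma}

\begin{proof}
The conditions define $U$ consistently on the union $N$ of neighbourhoods $N_\infty$, $N_C$, $N_L$ of infinity, $C$ and $L$. The space $X\setminus C_0$ is homotopy equivalent to $\Sigma$ with a torus attached along $\gamma$. So it is aspherical, with fundamental group $\Pi=\pi_1\Sigma*_\Z\Z^2$. It suffices to factor $U_*:\pi_1(N\setminus C)\to\Pi$ through $\pi_1(X\setminus C)$.

The group $\pi_1(N_\infty\setminus C)$ surjects onto $\Pi$. Using $\phi$ in the double cover, we see that it also surjects onto $\pi_1(X\setminus C)$, with the same kernel. This gives an isomorphism $\iota:\pi_1(X\setminus C)\to\Pi$, equal to $\phi_*^{-1}$ on the subgroup of index two.

By construction, $\iota$ and $U_*$ agree on $\pi_1((N_\infty\cup N_C)\setminus C)$. They also agree on a subgroup of index two in $\pi_1(N_L\setminus C)\cong\Pi$. The image of that subgroup has trivial centralizer, since it contains a finite index subgroup of $\pi_1\Sigma$. Homomorphisms which agree on a normal subgroup, whose image has trivial centralizer, are equal. So $\iota$ and $U_*$ agree on $\pi_1(N_L\setminus C)$, and van Kampen's theorem finishes the proof.
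\end{proof}

Our screens will lie in the cover $\hat X=T^*(\R\times S^1)$ associated with $\gamma$, which we regard as the cover of $\tilde X$ associated with $\gamma_1$. There $(x,y,\xi,\eta)$ are global coordinates.

Say that a Hamiltonian diffeomorphism has \emph{size} at most $c$ if its functor $\Phi$ admits maps $T_{-c}\to\Phi\to T_c$ which are isomorphisms for $t\gg0$. Sizes are subadditive and invariant under inversion. A Hamiltonian with $|H|\leq c$ gives size at most $c$. For functions $h:\hat X\to\R$ and $G:\R\to\R$, write $\psi^h_G$ for the time-one map of $G\circ h$.

\begin{lemma}\label{size}
Let $h$ and $h'$ equal $x$ outside a compact set. Then the size of $\psi^{h'}_G(\psi^h_G)^{-1}$ is bounded uniformly over all monotone $G$ with compactly supported derivative.
\end{lemma}

\begin{proof}
We may take $h=x$. Let $k=a(\xi)b(\eta)$, where $a'$ and $b$ are non-negative and compactly supported, with $a'b\geq|h'-x|$. Its flow $\phi_s$, suitably oriented, satisfies $x\circ\phi_{-1}\leq h'\leq x\circ\phi_1$. So $G\circ h'$ lies between the two Hamiltonians $G\circ x\circ\phi_{\pm1}$, each of which differs from $G\circ x$ on a compact set only. With $\psi=\psi^x_G$, it suffices by (S2) to bound the sizes of
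\[
\phi_s^{-1}\psi\,\phi_s\psi^{-1},\qquad s=\pm1 .
\]
As $s$ varies, this is a compactly supported isotopy, whose Hamiltonian is bounded by $2\sup|k|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{descent}]
Enlarge $R_0$ so that $U$ and $\phi$ are the identity for $r\geq R_0$. Let $\hat U,\hat\phi$ be their lifts to $\hat X$, and put
\[
z_0=x+i\xi,\qquad z_1=z_0\circ\hat U\circ\hat\phi .
\]
These functions have the same zero set. They agree near that set, along the zero-section, and for $r\geq R_0$. Their real parts differ by a bounded amount. So by interpolating where $|x|$ is large, we can arrange that $z_1=z_0$ outside a compact set, without changing $z_1$ where its real part is small. Since $H^1_c(\hat X)=0$, we then have $z_1=z_0e^v$, where $v$ is compactly supported and vanishes near $\{z_0=0\}$.

Write $z_0e^{tv}=h_t+ik_t$ for $t\in[0,1]$. Choose $w>0$ such that $\{|x|\leq w\}$ embeds in $\Sigma$, and such that $v$ vanishes near the sets $\{|h_t+ik_t|\leq2w\}$. Let $\Sigma_\pm\subset\Sigma$ be the annuli $\{w/4\leq\pm x\leq w/2\}$, and choose small balls $B_\pm$ in their interiors. The screens will have the form
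\begin{equation}\label{form}
A_s=\Omega\big(\gr(\pm s\,df)\big),
\end{equation}
with $f$ supported in the middle of $B_\pm$. The diffeomorphism $\Omega$ may depend on $f$, but its size will be bounded independently of $f$. Hence $f$ can be chosen to satisfy \eqref{tall}. Put $u=\pi U$.

\emph{Screens which are graphical near $L$.} Inside the slab $\{|h_t|<w\}$, the function $k_t$ vanishes only on $\Gamma=\{|x|<w,\ \xi=0\}$. Near $\Gamma$, the flow of $h_t$ is $\partial_\xi$. So an orbit through $\Gamma$ has $k_t>0$ at all later times and $k_t<0$ at all earlier times. In particular it never returns to $\Gamma$. Let $g_t(x,y,\xi,\eta)$ be the point reached from $(x,y,0,\eta)\in\Gamma$ after time $\xi$. Then $g_0$ is the identity.

We claim that for every $T$, the map $g_1$ agrees on $W=\{|x|\leq w/2,\ |\xi|\leq T\}$ with a Hamiltonian diffeomorphism $\Omega'$, whose size is bounded independently of $T$.

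Subdivide $[0,1]$ so that $z_0e^{tv}$ changes by less than $w/10$ between consecutive values $t,t'$. Put $h''=h_t+\sigma(k_t)(h_{t'}-h_t)$, where $\sigma$ rises from $0$ to $1$ on $[0,w/2]$. By the choice of $w$, the function $h''$ equals $h_t$ on the lower half of the slab for $t$, and equals $h_{t'}$ on the upper half of the slab for $t'$. So the corresponding map $g''$ equals $g_t$ for $\xi\leq0$, and equals $g_{t'}$ for $\xi\geq0$.

Take $G$ as in Lemma \ref{size}, with $G'=2T$ on $[-w/2,w/2]$. In each of these parametrizations, the corresponding map $\psi_G$ adds $2T$ to $\xi$. Hence, on $W$,
\[
g''=\psi^{h''}_G(\psi^{h_t}_G)^{-1}g_t,\qquad
g_{t'}=\psi^{h_{t'}}_{-G}(\psi^{h''}_{-G})^{-1}g'' .
\]
Lemma \ref{size} now proves the claim.

Given $f$, choose $T>\sup|df|$, and use $\Omega=\hat\phi\,\Omega'$ in \eqref{form}. Here the Hamiltonian of $\hat\phi$ is cut off far away, which does not increase its supremum. The moving part is the image under $\hat\phi g_1$ of that of $\gr(\pm s\,df)$. Since $h_1\circ g_1=x$, the zones lie in $u^{-1}(\Sigma_\pm)$.

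Suppose that a point $\hat\phi g_1(e)$ of the moving part lies over $L$. Then $g_1(e)$ is on the zero-section, so $k_1$ vanishes there. Since orbits do not return, $e\in\Gamma$. Thus $g_1$ is the identity near $e$, and $\hat\phi$ is the lift of $j$ there. The gradings also agree, because $\Omega'$ is the identity near $\Gamma\cap W$, which is connected and unbounded. So these screens are graphical near $L$.

\emph{The remaining screens.} Since $\Sigma$ is aspherical and $\pi_1(\{r\geq R_0\})$ surjects onto $\pi_1X$, there is a homotopy $u_t$ from $u$ to $\pi$ which is constant for $r\geq R_0$. Fix $t$, and let $h=x\circ\hat u_t$, modified as before to equal $x$ where $|x|$ is large.

Use $\Omega=\psi^h_G(\psi^x_G)^{-1}$ in \eqref{form}, with $G'$ very large on $[-w/2,w/2]$. The map $(\psi^x_G)^{-1}$ preserves $x$, and takes the moving part into the region where $h=x$. The map $\psi^h_G$ preserves $h$. So by Lemma \ref{size} we obtain screens with zones in $u_t^{-1}(\Sigma_\pm)$.

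For nearby $t,t'$, the sets $u_t^{-1}(\Sigma_+)$ and $u_{t'}^{-1}(\Sigma_-)$ are disjoint. At the end of the homotopy the zones lie over $\Sigma_+\cup\Sigma_-$. Proposition \ref{chain} therefore applies.
\end{proof}

{\em References.} For compactness and intersection theory of punctured curves see \cite{BEHWZ,Si}. Descent from a double cover is also the strategy of \cite{GWY}, where it is carried out with invariant rulings. The use of a chain of successively disjoint hypersurfaces is borrowed from connectivity arguments for arc complexes and for Kakimizu's complex of Seifert surfaces.

\section{Proof of Theorem \ref{main}}\label{s:proof}

Since $L$ is exact, a compactly supported exact change of the Liouville form makes it standard in the coordinates $j$. Its flow then extends $j$ to a symplectic embedding $X\to X$, with $\pi j$ still homotopic to $\pi$.

Put $T=2R_0+2$. Choose a cutoff $\sigma:X\to[0,1]$, equal to $1$ near $j(\{r\leq T\})$ and supported in $j(\{r<T+1\})$. Let $D$ bound the lengths of the tracks of the homotopy on $\{r\leq T+1\}$. The sheaf of $L$ is $c_0$-close to $\O_0$ for some $c_0$, because it is zero for $t\ll0$ and constant for $t\gg0$. Put
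\[
c=c_0+TD,\qquad\rho_0=4c+2 .
\]
All these data lift to any finite cover, with the same constants.

Orientable surface groups are residually free \cite{B}, and hence residually finite $2$-groups. So there is a tower of double covers of $\Sigma$ whose top $\Sigma'$ has arbitrarily large injectivity radius. Choose it to contain three disjoint embedded balls of radius $2\rho_0+D$, and work on $\Sigma'$.

Let $q$ be the centre of the first ball. Take $f\geq0$ supported within distance $\rho_0$ of $q$, with $|df|\leq T$ and $f(q)\geq(T-1)\rho_0$. Then \eqref{tall} holds. The isotopy $A_s=j(\gr(s\,df))$ is generated by the non-negative Hamiltonian
\[
H=\sigma\cdot(f\circ\pi\circ j^{-1})+(1-\sigma)\cdot(f\circ\pi),
\]
cut off for large $r$. We have $|H-f\circ\pi|\leq TD$ before cutting off, and we cut off $f\circ\pi$ in the same way. By (S2), $\A_1$ is $c$-close to $\O_f$.

So $A_s$ is an upper screen. It is graphical near the lift of $L$, and its zone lies over the first ball. The same construction with $-f$ gives a lower screen over the second ball, and both zones miss the fibres over the third. By Proposition \ref{chain}, with $m=0$, the lift of $L$ to $T^*\Sigma'$ is Hamiltonian isotopic to the zero-section.

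Applying Proposition \ref{descent} at each step down the tower proves the same for $L$. \qed

\smallskip
{\em References.} Passing to a large cover first, and descending afterwards, parallels Gabai's treatment of homotopy hyperbolic three-manifolds. Towers of double covers go back to the Shapiro--Whitehead proof of Dehn's lemma.

\end{document}
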